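\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\ul}{\underline}
\newcommand{\wh}{\widehat}
\newcommand{\perfd}{\mathrm{perfd}}
\newcommand{\ep}{e_{\mathrm{perfd}}}
\newcommand{\sg}{s_{\mathrm{perfd}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
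\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Localization and semicontinuity for perfectoid signature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R$ be an excellent normal domain of characteristic zero such that the residue fields of $R/p$ are $F$-finite. We show that the perfectoid Hilbert-Kunz multiplicity is upper semicontinuous on $\Spec R/p$, and that the perfectoid signature of a log $\Q$-Gorenstein pair is lower semicontinuous there. When $R$ is complete and local, we show that the BCM test ideal commutes with localization at every prime containing $p$. No finite type hypothesis is needed. The proofs compute the slope at infinity of a convex function whose initial slope was computed by Taylor in characteristic $p$.
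\end{abstract}

\maketitle

\section{Introduction}

A good measure of singularities satisfies the implication
\[
\p\subseteq\q\quad\Longrightarrow\quad R_\p \text{ is at most as singular as } R_\q,
\]
and it worsens only along closed sets. In characteristic $p$, the Hilbert-Kunz multiplicity and the $F$-signature have both properties \cite{Kun76,AE05,Smi16,Pol18}. Cai, Lee, Ma, Schwede, and Tucker \cite{CLMST} carried these invariants to mixed characteristic as the \emph{perfectoid Hilbert-Kunz multiplicity} $\ep$ and the \emph{perfectoid signature} $\sg$. Their construction takes place in one complete local ring, and the proofs from characteristic $p$, which apply a single Frobenius map at all points, are not available. To our knowledge, both properties have remained open. We prove them.

\begin{theorem}\label{thm:semi}
Let $R$ be an excellent normal domain of characteristic zero, and let $p$ be a prime number such that the residue fields of $R/p$ are $F$-finite.
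\begin{enumerate}
\item If $\p\subseteq\q$ are primes containing $p$, then
\[
\ep(R_\p)\le\ep(R_\q)\qquad\text{and}\qquad \sg(R_\p)\ge\sg(R_\q).
\]
\item The function $\p\mapsto\ep(R_\p)$ is upper semicontinuous on $\Spec R/p$.
\item Suppose $R$ has a dualizing complex, $\Delta\ge0$, and $K_R+\Delta$ is $\Q$-Cartier. Then $\p\mapsto\sg(R_\p,\Delta)$ is lower semicontinuous on $\Spec R/p$. In particular, the primes at which $(\wh{R_\p},\Delta)$ is BCM-regular form an open subset of $\Spec R/p$.
\end{enumerate}
\end{theorem}

The BCM test ideal $\tau(R,\Delta)$ of Ma and Schwede \cite{MS21} has an older localization problem of the same kind. It is singled out in \cite{MSTWW} as the main limitation of the theory, and is solved there at primes where the pair has simple normal crossings and $\lfloor\Delta\rfloor=0$. The best result we know is that of \cite{BMP24}, which uses the $p$-adic Riemann-Hilbert correspondence to treat schemes of finite type over a complete discrete valuation ring. Our second theorem removes the finite type hypothesis in residue characteristic $p$.

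\begin{theorem}\label{thm:tau}
Let $R$ be a complete normal local domain of mixed characteristic $(0,p)$ with $F$-finite residue field. Suppose $\Delta\ge0$ and $K_R+\Delta$ is $\Q$-Cartier. Then for every prime $\p$ containing $p$,
\[
\tau(R,\Delta)\cdot\wh{R_\p}=\tau(\wh{R_\p},\Delta).
\]
The same holds for the test module $\tau(\omega_R)$, with no hypothesis on $K_R$.
\end{theorem}

The results of \cite{BMP24} also cover primes of characteristic zero, about which we prove nothing.

The idea comes from Taylor's proof of inversion of adjunction for $F$-signature \cite{Tay}, which builds on \cite{BST}. Taylor uses that $t\mapsto s(R,\Delta+tD)$ is convex, identifies its slope at $t=1$ with an invariant of the smaller ring $\mathcal O_D$, and reads off an inequality. We continue the same function toward $t=-\infty$. The slope at that end is again an invariant of a smaller ring, namely a localization.

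\begin{theorem}\label{thm:slopeintro}
Let $(R,\m)$ be a local ring as in Theorem \ref{thm:semi}. Let $\p\ni p$ be a prime with $\dim R/\p=1$, let $f\in\m\setminus\p$, and let $J$ be a $\p$-primary ideal. Then $n\mapsto\ep(J+(f^n))$ is concave, and
\[
\lim_{n\to\infty}\frac{\ep(J+(f^n))}{n}=\ell(R/(\p,f))\cdot\ep(JR_\p).
\]
\end{theorem}

A nonnegative convex function which vanishes at $0$ is identically zero exactly when its slope at infinity is zero. This is how a version of Theorem \ref{thm:slopeintro} yields Theorem \ref{thm:tau}.

Identifying the slope takes some preparation. The invariants of \cite{CLMST} are defined for perfect residue fields and depend a priori on a system of parameters, a dependence recorded as unresolved in \cite[Section 8]{CFM}. Localization makes the residue field imperfect and changes the parameters. We therefore isolate the inequality responsible for convexity, and show that it determines $\ep$ once the values on parameter ideals are given (Theorem \ref{thm:char}). The slope can then be recognized by a computation with Hilbert-Samuel multiplicities. The same characterization shows that our invariants agree with those of \cite{CLMST} for every choice of parameters.

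Section \ref{sec:back} collects background. In Section \ref{sec:covers} we study normalized length on Galois covers, and in Section \ref{sec:char} we prove the characterization and relate it to test ideals. The theorems above are proved in Section \ref{sec:main}. Section \ref{sec:comp} treats flat maps and lists some questions.

\section{Test Ideals, Normalized Length, and Perfectoidization}\label{sec:back}

\subsection{Conventions}
We say that a local ring $(R,\m)$ \emph{satisfies $(*)$} if it is an excellent normal domain of characteristic zero with $F$-finite residue field of characteristic $p$. This condition passes to $\wh R$ and to localizations at primes containing $p$ \cite{Kun76}. We write $d=\dim R$, and $R^+$ for the absolute integral closure. An ideal in an $R$-algebra is \emph{open} if it contains a power of $\m$. If $S$ is a finite $R$-algebra and $Q\subseteq S$ is open, $e_R(Q;S)$ is the $d$-dimensional Hilbert-Samuel multiplicity, with lengths taken over $R$. For a system of parameters $\ul y$ and $u\in M$, we write $[u/\ul y]\in H^d_\m(M)$ for the \v Cech class of $u/y_1\cdots y_d$.

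We use the following standard facts; see \cite[Section 2.1]{CS} and \cite{BIM}. Perfectoid rings are reduced. Up to $p$-completion, they are stable under tensor products, products, filtered colimits, localizations, and quotients by ideals of the form $(g^{1/p^\infty})$. They are stable under completion along finitely generated ideals containing $p$. The $p$-completion of $R^+$ is perfectoid.

An algebra is \emph{big Cohen-Macaulay} (BCM) if every system of parameters is a regular sequence on it. By Bhatt's theorem \cite{Bha}, the $p$-completion of $R^+$ is BCM when $R$ is a complete local domain.

\subsection{Test Ideals}\label{sub:tau}
Let $R$ be complete and satisfy $(*)$. Let $M$ be a nonzero fractional ideal, and let $\theta\ne0$ be a root of an element of $\Frac R$ with $\theta M\subseteq R^+$. Let $Z(M,\theta)$ be the set of $\xi\in H^d_\m(M)$ such that $\theta\xi$ vanishes in $H^d_\m(B')$ for some perfectoid BCM $R^+$-algebra $B'$. Let
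\[
\tau(M,\theta)\subseteq\Hom_R(M,\omega_R)
\]
be its annihilator under local duality. The test module is $\tau(\omega_R)=\tau(R,1)$. If $n(K_R+\Delta)=\dv(h)$, then $\tau(R,\Delta)=\tau(R(K_R),h^{1/n})\subseteq R$. One sufficiently large $B'$ computes this ideal, and the pair is \emph{BCM-regular} if $\tau(R,\Delta)=R$; see \cite[Section 6]{MS21} and \cite[Section 2]{MSTWW}.

\subsection{Colength Functions}
The next definition is an ideal-theoretic variant of the notion of a Sylvester rank function \cite{Sch}.

\begin{definition}
Let $T$ be an algebra over a Noetherian local ring $(R,\m)$. A \emph{colength function} on $T$ is a function $\Lambda$ from finitely generated open ideals to $[0,\infty)$ such that $\Lambda(T)=0$ and
\begin{equation}\label{eq:C}
0\le\Lambda(J)-\Lambda(J+(az))\le\Lambda(I)-\Lambda(I+(z))
\end{equation}
for all $a,z\in T$ and all $I,J$ with $aI\subseteq J$.
\end{definition}

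An additive length function on modules gives an example, because multiplication by $a$ maps $(I+(z))/I$ onto $(J+(az))/J$. Colength functions pull back along ring maps and are stable under averages and pointwise limits. They are the same on $T$ as on its $\m$-adic completion.

For an arbitrary open ideal $J$, let $\Lambda(J)$ be the infimum over its finitely generated open subideals. Then \eqref{eq:C} still holds, and $\Lambda$ turns directed unions into infima.

\begin{lemma}[cf.\ \cite{BST,Tay}]\label{lem:basic}
Let $\Lambda$ be a colength function on $T$.
\begin{enumerate}
\item $\Lambda$ reverses inclusions, and $\Lambda(J)-\Lambda(J+(a))\le\Lambda(I)$ if $aI\subseteq J$. In particular, $\Lambda(JT)\le\ell(R/J)\Lambda(\m T)$ for open $J\subseteq R$.
\item If $J+(f)$ is open, then $n\mapsto\Lambda(J+(f^n))$ is concave on $\Z_{\ge0}$ and vanishes at $0$.
\item If $\epsilon$ is idempotent, then $\Lambda(J)=\Lambda(J+(\epsilon))+\Lambda(J+(1-\epsilon))$.
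\end{enumerate}
\end{lemma}
\begin{proof}
For (1), put $a=1$ or $z=1$ in \eqref{eq:C}. For (2), apply \eqref{eq:C} to $f\cdot(J+(f^n))\subseteq J+(f^{n+1})$ with $z=f^{n-1}$. In (3), the inequality $\le$ follows from (1). For $\ge$, apply \eqref{eq:C} to $J\subseteq J+(1-\epsilon)$ with $a=1$ and $z=\epsilon$.
\end{proof}

\subsection{Normalized Length}\label{sub:length}
Let $V$ be a Cohen ring with $F$-finite residue field $k$, and let $t_1,\dots,t_c\in V$ lift a $p$-basis. Put $A=V[[x_2,\dots,x_d]]$ and $x_1=p$. Choose compatible $p$-power roots of the $t_j$ and $x_i$ in $A^+$, and set
\[
A_n=A[t_j^{1/p^n},x_i^{1/p^n}]\quad(n\ge0),\qquad \m_n=(x_1^{1/p^n},\dots,x_d^{1/p^n})\quad(n\in\Z).
\]
We use $\m_n$ for the ideal with these generators in any algebra. The ring $A_n$ is regular with maximal ideal $\m_n$. Let $K_n=\Frac A_n$ and $K_\infty=\bigcup K_n$. Let $A_\infty$ and $B$ be the $p$-completions of $\bigcup A_n$ and $A^+$. Both are perfectoid.

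A \emph{torsion} module is an $A_\infty$-module killed by a power of $\m_0$. Such a module $M$ has a \emph{normalized length} $\lambda(M)\in[0,\infty]$, due to Faltings; see \cite[Section 2.2]{CLMST}. (The torsion modules are the same as for the perfect residue field $k^{1/p^\infty}$.) If $M$ is finitely generated and $M_n$ is the $A_n$-span of a fixed finite generating set, then
\[
\lambda(M)=\lim_n p^{-nd}\ell_{A_n}(M_n).
\]
In general, $\lambda(M)$ is the supremum over finitely generated submodules. The function $\lambda$ is additive on short exact sequences, and $\lambda(N\otimes_{A_n}A_\infty)=p^{-nd}\ell_{A_n}(N)$ for $N$ of finite length.

Let $v$ be the valuation of $K_\infty$ equal to $p^{-n}\operatorname{ord}_{\m_n}$ on $A_n$. It is the only extension of $v|_{K_n}$, since ramification index times residue degree equals the degree at each step. Fix an extension to $\Frac A^+$, also called $v$. For any extension $w$ of $v|_{K_\infty}$ and any $z\in B$, put
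\[
\bar w(z)=\min\{1,w(z')\},\qquad\text{where }z'\in A^+,\ z'\equiv z \bmod pB.
\]

\begin{lemma}\label{lem:mono}
Let $y\in A_\infty$ and $n\ge0$. Then $\lambda(A_\infty/(\m_n,y))\le\bar v(y)p^{-n(d-1)}$. If $\bar v(y)\ge dp^{-n}$, then $y\in\m_n$.
\end{lemma}
\begin{proof}
We have $A_\infty/\m_0=k^{1/p^\infty}[x_i^{1/p^\infty}]/(x_1,\dots,x_d)$, and $\bar v(y)$ is the least degree of a monomial in the image of $y$, truncated at $1$. The first claim is trivial if $\bar v(y)=1$. Otherwise $y$ has an initial monomial $x^a$ of degree $\bar v(y)$. The length in question is at most that of $A_\infty/(\m_n,x^a)$, which is at most $\sum a_ip^{-n(d-1)}$. For the second claim, a monomial of degree at least $dp^{-n}$ has an exponent at least $p^{-n}$.
\end{proof}

\subsection{Perfectoidization}

\begin{theorem}[{\cite[Theorems 7.4, 10.9, 10.11 and Section 8]{BS}}]\label{thm:BS}
Let $C\to C'$ be a map of finite, finitely presented $A_\infty$-algebras, and let $0\ne g\in A_m$.
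\begin{enumerate}
\item There is an initial perfectoid $C$-algebra $C_\perfd$. The map $A_\infty\to(A_\infty/g)_\perfd$ is surjective. Let $\g$ be its kernel.
\item If $C[1/g]\cong C'[1/g]$, then $\g$ kills the kernel and cokernel of $C_\perfd\to C'_\perfd$.
\item If $C[1/g]$ is finite \'etale over $A_\infty[1/g]$, then $C_\perfd/p^N$ is almost projective over $A_\infty/p^N$. That is, multiplication by any element of $\g$ factors through a free module.
\item If $\Spec C'\to\Spec C$ is surjective, then $C_\perfd$ maps isomorphically onto the equalizer of $C'_\perfd\rightrightarrows(C'\otimes_CC')_\perfd$.
\end{enumerate}
\end{theorem}

Parts (2), (3), and (4) are excision, almost purity, and arc descent. We call a module \emph{almost zero} if it is killed by a power of $\g$ for some $g$ as above. An \emph{almost isomorphism} is a map with almost zero kernel and cokernel. Such maps are stable under base change.

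\begin{lemma}[cf.\ \cite{CLMST}]\label{lem:almost}
We have $(\g,p^N)B=(g^{1/p^\infty},p^N)B$ for all $N$. The function $\bar v$ takes arbitrarily small values on $\g$, and almost zero torsion modules have normalized length zero.
\end{lemma}
\begin{proof}
The $p$-completions of $B/\g B$ and $B/(g^{1/p^\infty})$ are both initial among perfectoid $B/g$-algebras. This gives the first claim, and the second follows since $v(g^{1/p^e})\to0$. By Lemma \ref{lem:mono}, $\lambda(A_\infty/(\m_0+\g))=0$. A finitely generated almost zero torsion module has a finite filtration by quotients of this module.
\end{proof}

\section{Galois Covers}\label{sec:covers}

We keep the notation of Section \ref{sub:length}. A \emph{cover of level $m$} is a normal subring $S\subseteq A^+$, finite over $A_m$, whose fraction field is linearly disjoint from $K_\infty$ over $K_m$. It is \emph{Galois} if $\Frac S/K_m$ is Galois. Put
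\[
r_S=[S:A_m],\qquad S_\infty=S\otimes_{A_m}A_\infty,\qquad P_S=(S_\infty)_\perfd .
\]
We order covers by inclusion and level. A finite extension $L$ of $K_0$ gives a cover at every large level $m$, because $[LK_m:K_m]$ stabilizes. So Galois covers are cofinal, and the universal property gives
\begin{equation}\label{eq:colim}
B/p^N=\varinjlim_S P_S/p^N.
\end{equation}
For perfect $k$, the next two results are close to results of \cite{CLMST}. We prove them in the form we need.

\begin{lemma}\label{lem:galois}
Let $S$ be a Galois cover of level $m$ with group $\Gamma$, and write $P=P_S$, $r=r_S$.
\begin{enumerate}
\item $P^\Gamma=A_\infty$.
\item There are $0\ne g\in A_m$ and a constant $C$ such that, for all open $I\subseteq S$,
\[
\left|\lambda(P/IP)-p^{-md}\ell_{A_m}(S/I)\right|\le C\,\ell_S(S/(I,g)).
\]
\item $\lambda(M\otimes_{A_\infty}P)=r\lambda(M)$ for every torsion module $M$.
\end{enumerate}
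\end{lemma}
\begin{proof}
The maps $A_m\to S$ and $S\otimes_{A_m}S\to\prod_\Gamma S$ are surjective on spectra. Applying Theorem \ref{thm:BS}(4) to both gives (1).

Choose $g$ so that $S[1/g]$ is \'etale over $A_m[1/g]$. After replacing $g$ by a power, the idempotent of the diagonal gives $\sum a_i\otimes b_i\in S\otimes_{A_m}S$, killed by every $s\otimes1-1\otimes s$, with $\sum a_i\sigma(b_i)=g\delta_{\sigma,1}$ for $\sigma\in\Gamma$. Let $\Tr=\sum_\sigma\sigma\colon P\to A_\infty$. The map
\[
\beta\colon P\to S_\infty,\qquad z\mapsto\sum a_i\otimes\Tr(b_iz),
\]
is $S_\infty$-linear. Both of its composites with the natural map $S_\infty\to P$ are multiplication by $g$.

Put $F(M)=\lambda(M\otimes P)$ and $c=F(A_\infty/\m_0)$. By Theorem \ref{thm:BS}(3) and Lemma \ref{lem:almost}, $F$ is additive and turns directed unions into suprema. A finitely presented torsion module is filtered by copies of $A_\infty/\m_n$ for large $n$, so $F=c\lambda$ on such modules. For $n\gg0$, the finitely presented module $g\cdot(A_\infty/\m_{-n})$ is nonzero. The value of $F$ on it is $\lambda(g\cdot(P/\m_{-n}))$, which is at most $\lambda(S_\infty/\m_{-n})<\infty$ because of $\beta$. Hence $c<\infty$.

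Modulo $I$, the maps between $S_\infty$ and $P$ have cokernels killed by $g$. So the difference in (2) is at most $\lambda(P/(I,g))+\lambda(S_\infty/(I,g))$, and a composition series of $S/(I,g)$ gives (2).

Taking $I=\m_{-n}$ and $n\to\infty$ in (2) shows $c=r$. A finitely generated torsion module is a quotient of a finitely presented one by a directed union of finitely presented ones. So (3) holds for these modules, and then for all.
\end{proof}

\begin{proposition}\label{prop:LambdaA}
There is a colength function $\Lambda_A$ on $B$ with the following properties.
\begin{enumerate}
\item $\Lambda_A(IB)=\lambda(P_S/I)/r_S$ for every cover $S$ and open $I\subseteq P_S$.
\item $\Lambda_A(J:z)=\Lambda_A(J)-\Lambda_A(J+(z))$ for open $J\subseteq B$ and $z\in B$.
\item If $S\subseteq A^+$ is finite over $A$ and $Q\subseteq S$ is generated by a system of parameters, then $\Lambda_A(QB)=e_A(Q;S)/[S:A]$.
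\end{enumerate}
\end{proposition}
\begin{proof}
Let $S$ be a cover of level $m$, and let $S'$ be a larger Galois cover. By linear disjointness, the $r_S$ embeddings $\iota\colon S\to A^+$ over $A_m$ land in $S'$ and are permuted transitively by the group of $S'$. The map $S\otimes_{A_m}S'\to\prod_\iota S'$ is generically an isomorphism. By Theorem \ref{thm:BS}(2),
\begin{equation}\label{eq:split}
P_S\,\wh\otimes_{A_\infty}P_{S'}\longrightarrow\prod_\iota P_{S'}
\end{equation}
is an almost isomorphism. Reducing modulo $I$ and using Lemma \ref{lem:galois}(3) gives
\[
r_{S'}\lambda(P_S/I)=r_S\lambda(P_{S'}/IP_{S'})<\infty.
\]
Together with \eqref{eq:colim}, this shows that (1) defines a function on finitely generated open ideals of $B$. Any instance of \eqref{eq:C} descends to some $P_S$, where it follows from additivity of $\lambda$. Taking infima gives (1) for all open $I$.

For (2) we may assume that $J=IB$ with $I\subseteq P_S$, and that $z\in P_S$. Then $(I:z)B\subseteq J:z$, so (1) gives the inequality $\le$. Lemma \ref{lem:basic}(1) gives the other one.

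For (3) we may enlarge $S$ to a Galois cover of level $m$. Write $Q=(f_1,\dots,f_d)$. The $f_i$ form a regular sequence on $B$, so (2) gives $\Lambda_A(f_1^N,\dots,f_d^N)=N^d\Lambda_A(Q)$. Let $N\to\infty$ in Lemma \ref{lem:galois}(2). We get $\Lambda_A(Q)=e_{A_m}(Q;S)/(r_Sp^{md})=e_A(Q;S)/[S:A]$.
\end{proof}

The next lemma says that an ideal of comparatively large colength lies in a parameter ideal of about the same scale. The use of norms and Izumi's theorem follows Hochster and Huneke \cite{HH}.

\begin{lemma}\label{lem:key}
Let $S$ be a cover and let $\delta>0$. There is an integer $b\ge0$ such that, for all $n\ge0$ and all ideals $J\supseteq\m_n$ of $P_S$,
\[
\Lambda_A(JB)\ge\delta p^{-nd}\quad\Longrightarrow\quad JB\subseteq\m_{n+b}B.
\]
\end{lemma}
\begin{proof}
We may assume that $S$ is Galois, with group $\Gamma$ of order $r$. Put $L_n=K_n\Frac S$ and $L=\bigcup L_n$. We first find $C\ge1$ such that
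\begin{equation}\label{eq:izumi}
\bar w'(z)\le C\bar w(z)\quad\text{for all $z\in P_S$ and all extensions $w,w'$ of $v|_{K_\infty}$.}
\end{equation}

The valuation $v|_{K_\infty}$ has finitely many extensions to $L$. Choose $j$ so large that they are distinct on $L_j$. Then each is the only extension to $L$ of its restriction to $L_j$. These restrictions are divisorial valuations centered at the maximal ideal of the complete local domain $L_j\cap A^+$. By Izumi's theorem \cite{Rees}, there is $C$ with $w'\le Cw$ on that ring. For $y\in L_n\cap A^+$ with $n\ge j$, we have $w(N_{L_n/L_j}y)=[L_n:L_j]w(y)$. Hence $w'\le Cw$ on $L\cap A^+$.

Now let $z\in P_S$. By the universal property, its image in $B$ is fixed by $\Aut(\Frac A^+/L)$. Choose $z'\in A^+$ congruent to $z$ modulo $p$. All $h$ conjugates of $z'$ over $L$ are then congruent to $z'$ modulo $p$. Their product $y\in L\cap A^+$ satisfies $\bar w(z)=\min\{1,w(y)/h\}$ for every $w$. This proves \eqref{eq:izumi}.

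Let $J$ satisfy the hypothesis and let $z\in J$. The norm $y=\prod_\sigma\sigma z$ lies in $J$ and, by Lemma \ref{lem:galois}(1), in $A_\infty$. Lemma \ref{lem:mono} gives $\bar v(y)\ge\delta p^{-n}$. So $\bar v(\sigma z)\ge\delta p^{-n}/r$ for some $\sigma$. Each $\sigma$ lifts to an automorphism of $A^+$ fixing $K_\infty$, so \eqref{eq:izumi} gives $\bar v(\sigma z)\ge\delta p^{-n}/(Cr)$ for all $\sigma$.

Choose $i\ge0$ with $p^i\ge dCr/\delta$. By Lemma \ref{lem:mono}, the nonleading coefficients of $\prod_\sigma(X-\sigma z)$ lie in $\m_{n+i}A_\infty$. Hence $z^q\in\m_{n+i}B$, where $q=p^a\ge r$. With $z'$ as above, write $z'^q=\sum c_lx_l^{1/p^{n+i}}$ in $A^+$. The $q$th power of $z'-\sum c_l^{1/q}x_l^{1/p^{n+i+a}}$ is divisible by $p$, so this element is divisible by $p^{1/q}$. Thus $z\in\m_{n+i+a}B$, and we take $b=i+a$.
\end{proof}

\section{The Colength Function of $R^+$}\label{sec:char}

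\subsection{A Characterization}
We begin with a covering argument, in the spirit of the uniqueness of Haar measure.

\begin{proposition}\label{prop:unique}
Let $S$ be a cover, and let $\Lambda$ be a colength function on $P=P_S$ with $\Lambda(\m_n)=p^{-nd}$ for all $n\in\Z$. Then $\Lambda(J)=\Lambda_A(JB)$ for every open $J\subseteq P$.
\end{proposition}
\begin{proof}
Write $r=r_S$ and $\Lambda_0(J)=\Lambda_A(JB)=\lambda(P/J)/r$. Given an open ideal $J$ and $n\ge0$, take a composition series of the image of $A_n$ in $P/J$. It gives elements $z_1,\dots,z_N$ which generate the unit ideal modulo $J$, such that each ideal
\[
J_i=(J+(z_1,\dots,z_{i-1})):z_i
\]
contains $\m_n$. Here $N=N(n)$, and $\lim_n p^{-nd}N(n)\le\lambda(P/J)$. Additivity of $\lambda$ and Lemma \ref{lem:basic}(1) give
\begin{equation}\label{eq:pieces}
\Lambda_0(J)=\sum_i\Lambda_0(J_i),\qquad\Lambda(J)\le\sum_i\Lambda(J_i)\le Np^{-nd}.
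\end{equation}
In particular $\Lambda\le r\Lambda_0$. Let $\rho$ be the least constant with $\Lambda\le\rho\Lambda_0$. Then $\rho\ge1$, and $\mu=\rho\Lambda_0-\Lambda$ is nonnegative. It also reverses inclusions, since
\[
\Lambda(J)-\Lambda(J+(z))\le\Lambda(J:z)\le\rho\Lambda_0(J:z)=\rho\bigl(\Lambda_0(J)-\Lambda_0(J+(z))\bigr).
\]

We claim that $\rho=1$. Let $b$ be given by Lemma \ref{lem:key} for $\delta=1/4r$, and let $\varepsilon>0$. By minimality of $\rho$, there is $J$ with $a=\Lambda_0(J)>0$ and $\mu(J)<\varepsilon a$. Choose $n$ so large that $N\le2rap^{nd}$. By \eqref{eq:pieces}, $\sum\mu(J_i)<\varepsilon a$.

The indices with $\Lambda_0(J_i)<\delta p^{-nd}$ contribute at most $a/2$ to $\sum\Lambda_0(J_i)=a$. Every index contributes at most $p^{-nd}$, so there are at least $ap^{nd}/2$ other indices. One of these has $\mu(J_i)\le2\varepsilon p^{-nd}$. By Lemma \ref{lem:key}, this $J_i$ lies in the contraction $\mathfrak b$ of $\m_{n+b}B$ to $P$. We have $\Lambda_0(\mathfrak b)=p^{-(n+b)d}$ and $\Lambda(\mathfrak b)\le\Lambda(\m_{n+b})=p^{-(n+b)d}$. Therefore
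\[
(\rho-1)p^{-(n+b)d}\le\mu(\mathfrak b)\le\mu(J_i)\le2\varepsilon p^{-nd}.
\]
Since $b$ does not depend on $\varepsilon$, the claim follows.

Now $\mu(\m_n)=0$ for all $n\in\Z$. Every open ideal contains some $\m_n$, so $\mu=0$.
\end{proof}

\begin{theorem}\label{thm:char}
Let $R$ satisfy $(*)$. There is exactly one colength function $\Lambda_R$ on $R^+$ such that
\begin{equation}\label{eq:norm}
\Lambda_R(QR^+)=\frac{e_R(Q;S)}{[S:R]}
\end{equation}
for every normal $S\subseteq R^+$ finite over $R$ and every open ideal $Q\subseteq S$ generated by $d$ elements.
\end{theorem}
\begin{proof}
Choose a system of parameters $p,x_2,\dots,x_d$ of $R$, and lifts $t_j\in R$ of a $p$-basis of the residue field. A Cohen ring containing the $t_j$ gives a finite inclusion $A\subseteq\wh R$.

For existence, let $J$ be an open ideal of $S$. Define $\Lambda_R(JR^+)$ to be the average of $[\wh R:A]\Lambda_A(\iota(J)B)$ over the $R$-embeddings $\iota\colon S\to\wh R^+=A^+$. This is a colength function. By excellence, $\wh S$ is a product of normal domains $\wh S_\fP$, indexed by the maximal ideals of $S$. The factor $\wh S_\fP$ accounts for $[\wh S_\fP:\wh R]$ embeddings, so Proposition \ref{prop:LambdaA}(3) gives \eqref{eq:norm}.

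For uniqueness, let $\Lambda$ satisfy \eqref{eq:norm}, and let $J$ be an open ideal in a normal finite extension $S_0$ of $R$. Regard $\Lambda$ as a colength function on the $\m$-adic completion $T$ of $R^+$. Choosing roots of the $x_i$ and $t_j$ in $R^+$ makes $T$ a perfectoid $A_\infty$-algebra. Let $S$ be the normalization of $S_0[x_i^{1/p^m},t_j^{1/p^m}]$. The fraction field of each $\wh S_\fP$ is a factor of $\wh{S_0}\otimes_AK_m$, and the number of such factors stabilizes as $m$ grows. So for large $m$, each $\wh S_\fP$ is isomorphic over $A_m$ to a cover of level $m$. Let $P_\fP$ be the associated perfectoid ring and $\epsilon_\fP\in T$ the associated idempotent.

The universal property gives $P_\fP\to T/(1-\epsilon_\fP)$. Hence $I\mapsto\Lambda(IT+(1-\epsilon_\fP))$ is a colength function on $P_\fP$. The ideal $\m_n+(1-\epsilon_\fP)$ is generated by the $d$ elements $\epsilon_\fP x_i^{1/p^n}+1-\epsilon_\fP$. By approximating them, we see that it is extended from an open ideal with $d$ generators in a finite extension of $S$. So \eqref{eq:norm} gives
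\[
\Lambda(\m_n+(1-\epsilon_\fP))=c_\fP\,p^{-nd}\qquad(n\in\Z),
\]
where $c_\fP>0$ does not depend on $\Lambda$. By Proposition \ref{prop:unique}, $\Lambda(JT+(1-\epsilon_\fP))$ does not depend on $\Lambda$. By Lemma \ref{lem:basic}(3), $\Lambda(J)$ is the sum of these numbers.
\end{proof}

When $R$ is complete, uniqueness gives $\Lambda_R=[R:A]\Lambda_A$, and shows that this function is invariant under $\Aut(R^+/R)$.

\begin{definition}
For $R$ satisfying $(*)$ and open $J\subseteq R$, put $\ep(J)=\Lambda_R(JR^+)$. Put $\ep(R)=\ep(\m)$ and
\[
\sg(R)=\inf_{J\subsetneq J'\text{ open}}\frac{\ep(J)-\ep(J')}{\ell(J'/J)}.
\]
\end{definition}

\begin{remark}
These invariants depend only on $\wh R$. Suppose $R$ is complete with perfect residue field, and put $P=(R\otimes_AA_\infty)_\perfd$. The invariants of \cite{CLMST} are $\lambda(P/JP)$ and $\lambda(P/I_\infty)$, where $I_\infty$ consists of those $z$ for which $R\to P$, $1\mapsto z$, does not split. They agree with ours.

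Indeed, for large $m$ the normalization of $R\otimes_AA_m$ is a product of covers whose degrees add up to $[R:A]$. So Theorem \ref{thm:BS}(2), Proposition \ref{prop:LambdaA}(1), and invariance give $\lambda(P/JP)=\ep(J)$. Next, $JP:u\subseteq I_\infty$ whenever $u\in R\setminus J$. By \cite[Section 2.1]{CLMST}, $I_\infty$ is the increasing union of the ideals $I_tP:u_t$, where $I_t$ is a cofinal decreasing sequence of irreducible open ideals and $u_t$ generates the socle of $R/I_t$. Hence $\lambda(P/I_\infty)=\sg(R)$.
\end{remark}

\subsection{Local Cohomology}
Let $R$ be complete. For $\eta\in H^d_\m(R^+)$, put $\|\eta\|=\Lambda_R(\Ann_{R^+}\eta)$. By Bhatt's theorem, $\Ann[z/\ul y]=(\ul y):z$. So for $M,\theta$ as in Section \ref{sub:tau} and $u\in M$, Proposition \ref{prop:LambdaA}(2) gives
\begin{equation}\label{eq:size}
\|\theta[u/\ul y]\|=\Lambda_R(\ul y)-\Lambda_R(\ul y,\theta u).
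\end{equation}
If $R$ is not complete, we compute $\|\theta\xi\|$ over $\wh R$. Formula \eqref{eq:size} remains valid, because the conjugates of $\theta u$ differ by roots of unity.

For perfect residue fields, the next statement is essentially \cite[Theorem F]{CLMST}.

\begin{proposition}\label{prop:null}
Let $R$ be complete and satisfy $(*)$. A class $\eta\in H^d_\m(R^+)$ vanishes in the local cohomology of some perfectoid BCM $R^+$-algebra if and only if $\|\eta\|=0$. In particular, $Z(M,\theta)$ is the submodule $\{\xi:\|\theta\xi\|=0\}$.
\end{proposition}
\begin{proof}
Write $\eta=[z/\ul x^{p^n}]$ with $z$ in a Galois cover $S$. Put $P=P_S$, $Q=\m_{-n}$, and $J=QP:z$. Then $\|\eta\|$ is a positive multiple of $\lambda(P/J)$. Let $g$ be as in Lemma \ref{lem:galois}.

Suppose $\lambda(P/J)=0$. A nonzero cyclic submodule of $A_\infty/Q$ is defined at a finite level, so it has positive length. Hence every $A_\infty$-linear map $P/QP\to A_\infty/Q$ kills $z$. Theorem \ref{thm:BS}(3) gives $\g z\subseteq QP$, and Lemma \ref{lem:almost} gives $g^{1/p^e}z\in QB$ for all $e$.

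Now we use Gabber's construction. Invert the element $(g^{1/p^e})_e$ in $\prod_eB$, and let $B'$ be the $\m$-adic completion of the result. It is perfectoid, and $z\in QB'$. The parameters form a regular sequence on it, because they do on $B$, and because for fixed $j$ we have $g^{j/p^e}\notin\m_0B$ when $e\gg0$. So $B'$ is BCM and kills $\eta$.

Conversely, suppose $z\in QB'$ for a perfectoid BCM $R^+$-algebra $B'$. It is a $B$-algebra, and the generators of each $\m_j$ form a regular sequence on it. So it is faithfully flat over $A_\infty$ modulo every open ideal. Thus multiplication by $z$ embeds $(P/J)\otimes_{A_\infty}B'$ in $(P/QP)\otimes_{A_\infty}B'$. By \eqref{eq:split} with $S'=S$, this map is almost isomorphic to the product of the maps
\[
\sigma(z)\colon B'/\sigma(J)B'\longrightarrow B'/QB'\qquad(\sigma\in\Gamma).
\]
The map for $\sigma=1$ is zero, so $B'/JB'$ is almost zero.

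If $\lambda(P/J)>0$, then also $\lambda(P/(J+\m_0))>0$. Lemma \ref{lem:key} then gives $JB'\subseteq\m_bB'$ for some $b$. So $A_\infty/\m_b\subseteq B'/\m_bB'$ is almost zero, contradicting Lemma \ref{lem:almost}.

Finally, we have shown that $\|\eta\|=0$ if and only if some ideal $(g^{1/p^\infty})$ with $g\ne0$ kills $\eta$. Such classes form a submodule.
\end{proof}

\begin{definition}
Suppose $\Delta\ge0$ and $n(K_R+\Delta)=\dv(h)$. Let $\theta=h^{1/n}$, and let $\xi_0$ generate the socle of $H^d_\m(R(K_R))$. Put $\sg(R,\Delta)=\|\theta\xi_0\|$.
\end{definition}

By Proposition \ref{prop:null}, this number is positive if and only if $(\wh R,\Delta)$ is BCM-regular.

For $\Delta=0$ it equals $\sg(R)$. Indeed, take $R$ complete. The map $\theta\colon R(K_R)\otimes R^+\to R^+$ is an isomorphism in codimension one, hence on $H^d_\m$. So $\Ann\theta\xi_0=\bigcup_t(I_tR^+:u_t)$, and this ideal contains $JR^+:u$ whenever $u\in R\setminus J$. A signature of pairs attached to a choice of parameters is studied in \cite[Section 8]{CFM}. We do not use it.

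\begin{lemma}\label{lem:socle}
For $\xi\in H^d_\m(R(K_R))$, we have $\|\theta\xi\|\ge\ell(R\xi)\,\sg(R,\Delta)$.
\end{lemma}
\begin{proof}
Assume $R$ is complete, and put $\mathfrak a=\Ann_{R^+}\theta\xi$. Take a saturated chain $\Ann_R\xi=I_0\subset\dots\subset I_l=R$ with $I_i=I_{i-1}+(z_i)$. Since $R/I_0$ is Gorenstein, there is $a_i\in(I_0:I_{i-1})\setminus(I_0:I_i)$. Then $a_iz_i\xi$ generates the socle, so $(\mathfrak a+I_{i-1}R^+):z_i\subseteq\Ann\theta\xi_0$. Now add up using Proposition \ref{prop:LambdaA}(2).
\end{proof}

\section{Proofs of the Main Theorems}\label{sec:main}

We will twice use the following observation. Consider a function on the finitely generated ideals $J\subseteq R^+$ that contain a power of $\p$. If it satisfies \eqref{eq:C}, vanishes on the unit ideal, and depends only on $JR_\p^+$, then by clearing denominators it defines a colength function on $R^+_\p=(R_\p)^+$.

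\subsection{The Slope at Infinity}
In this subsection $R$ satisfies $(*)$, $\p\ni p$ is a prime with $\dim R/\p=1$, and $f\in\m\setminus\p$. Put $\kappa=\ell(R/(\p,f))$. The following contains Theorem \ref{thm:slopeintro}.

\begin{theorem}\label{thm:slope}
Let $J\subseteq R^+$ be a finitely generated ideal containing a power of $\p$. Then $n\mapsto\Lambda_R(J+(f^n))$ is concave, and
\[
\lim_{n\to\infty}\frac1n\Lambda_R(J+(f^n))=\kappa\,\Lambda_{R_\p}(JR_\p^+).
\]
\end{theorem}
\begin{proof}
Concavity is Lemma \ref{lem:basic}(2). So the limit, which we call $\Lambda'(J)$, exists and satisfies \eqref{eq:C}. Suppose $\p^a\subseteq J$ and $sz\in J$ with $s\in R\setminus\p$. Then
\[
0\le\Lambda_R(J+(f^n))-\Lambda_R(J+(z,f^n))\le\Lambda_R(\p^a+(s)),
\]
so $\Lambda'(J)=\Lambda'(J+(z))$. Hence $\Lambda'$ is a colength function on $R_\p^+$. By Theorem \ref{thm:char}, it remains to check that $\Lambda'/\kappa$ satisfies \eqref{eq:norm}.

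Let $S$ be a normal finite extension of $R$, and let $Q\subseteq S_\p$ be an open ideal with generators $\ul y=y_1,\dots,y_{d-1}\in S$. Changing the $y_i$ by elements of a high power of $\p S$ does not change $Q$. Since $\p S$ has height $d-1$, prime avoidance lets us arrange that $\dim S/(\ul y)\le1$. Write $(\ul y)=J\cap J'$, where $J=Q\cap S$ and no associated prime of $J'$ lies over $\p$. Choose $w$ in a high power of $\p$, so that $w\in J$, and outside the one-dimensional primes of $J'$. For $n\gg0$,
\[
J+(w+f^n)=J+(f^n),\qquad J'+(w+f^n)=J'+(w),
\]
and both ideals are open. So $Q_n=(\ul y,w+f^n)$ is open, and $Q_n+J=J+(f^n)$. Each generator of $J$ multiplies $J'+(w)$ into $Q_n$. By Lemma \ref{lem:basic}(1),
\[
\Lambda_R(J+(f^n))=\Lambda_R(Q_n)+O(1)=\frac{e_R(Q_n;S)}{[S:R]}+O(1).
\]
The associativity formula expresses $e_R(Q_n;S)$ as a sum over the minimal primes of $(\ul y)$. The primes of $J'$ contribute a constant. The primes over $\p$ contribute $n\kappa\,e_{R_\p}(Q;S_\p)$. Dividing by $n$ finishes the proof.
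\end{proof}

Suppose now that $R$ is a quotient of a Gorenstein local ring $G$. After dividing by a regular sequence, we may take $\dim G=d$. We use the same letters for primes and elements of $R$ and for their preimages and lifts in $G$. Then $\omega_R=\Hom_G(R,G)$ and $\Hom_R(M,\omega_R)=\Hom_G(M,G)$. Local duality pairs $\phi\colon M\to G$ with a class $[u/\ul y]$ to give $[\phi(u)/\ul y]\in H^d_\m(G)$, where $\ul y$ is a system of parameters of $G$. This vanishes if and only if $\phi(u)\in(\ul y)G$. The same holds over $G_\p$.

Let $M,\theta$ be as in Section \ref{sub:tau}, and let $\xi\in H^{d-1}_\p(M_\p)$. Up to a unit of $R_\p$, we can write $\xi=[u_0/\ul y]$, where $u_0\in M$, the elements $y_1,\dots,y_{d-1}$ lie in $\p$, and $\ul y,f$ is a system of parameters of $G$ for a suitable $f$. Let $J$ be the $\p$-primary component of $(\ul y)G$, and choose $s\in G\setminus\p$ with $sJ\subseteq(\ul y)G$. Put
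\[
u=su_0,\qquad\xi_n=[u/(\ul y,f^n)]\in H^d_\m(M),\qquad\psi(n)=\|\theta\xi_n\|,\qquad\psi(0)=0.
\]

\begin{corollary}\label{cor:convex}
The function $\psi$ is convex, and $\lim\psi(n)/n=\kappa\|\theta\xi\|$. Consequently, $\|\theta\xi\|=0$ if and only if $\|\theta\xi_n\|=0$ for all $n$.
\end{corollary}
\begin{proof}
By \eqref{eq:size}, $\psi(n)=\Lambda_R(\ul y,f^n)-\Lambda_R(\ul y,\theta u,f^n)$. The first term is linear by \eqref{eq:norm}, and the second is concave. Put $J_n=JR^++(f^n)$. Applying \eqref{eq:C} with $a=1$ and with $a=s$ gives
\[
\Lambda_R(J_n)-\Lambda_R(J_n+(\theta u))\le\psi(n)\le\Lambda_R(J_n)-\Lambda_R(J_n+(\theta u_0)).
\]
By Theorem \ref{thm:slope} and \eqref{eq:size} for $R_\p$, both bounds have slope $\kappa\|\theta\xi\|$ at infinity. Finally, convexity gives $0\le\psi(n)/n\le\kappa\|\theta\xi\|$ for every $n\ge1$.
\end{proof}

\begin{remark}
Suppose $M=R(K_R)$, $\theta=h^{1/n}$, and $\xi_1$ generates the socle. The formula for $\psi$ makes sense for rational exponents, and $\psi(1-t)=\sg(R,\Delta+t\dv f)$ for $0\le t\le1$. So $\psi$ continues the analogue of the function in \cite{Tay}. Its convexity uses that $\ul y,f$ are parameters. This is consistent with the failure of localization for tight closure of general ideals \cite{BM}.
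\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:tau}]
We prove the following more general statement. Let $R$ satisfy $(*)$ and be a quotient of a Gorenstein local ring. Let $N\subseteq\Hom_R(M,\omega_R)$ be a submodule whose completion is $\tau(\wh M,\theta)$. Then for every $\p\ni p$, the completion of $N_\p$ is $\tau(\wh{M_\p},\theta)$.

The conclusion at $\p$ is the hypothesis for $R_\p$. By induction along a saturated chain of primes, we may assume $\dim R/\p=1$. Let $\xi\in H^{d-1}_\p(M_\p)$, and use the notation above. Write $N(u)=\{\phi(u):\phi\in N\}\subseteq G$. Then
\begin{align*}
N_\p\text{ annihilates }\xi
&\iff N(u)\subseteq(\ul y)G &&\text{(choice of $s$)}\\
&\iff N(u)\subseteq(\ul y,f^n)G\text{ for all }n&&\text{(Krull)}\\
&\iff N\text{ annihilates every }\xi_n\\
&\iff\|\theta\xi_n\|=0\text{ for all }n&&\text{(duality, Proposition \ref{prop:null})}\\
&\iff\|\theta\xi\|=0&&\text{(Corollary \ref{cor:convex})}.
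\end{align*}
By Proposition \ref{prop:null}, the annihilator of $N_\p$ is $Z(\wh{M_\p},\theta)$. Matlis duality gives the result.
\end{proof}

\subsection{Semicontinuity}
Let $R$ be as in Theorem \ref{thm:semi}, and let $\p\ni p$ be a prime. For each $\q$ in the regular locus of $\Spec R/\p$, which is open and dense, choose $\ul f_\q$ in $R$ lifting a regular system of parameters of $(R/\p)_\q$.

\begin{proposition}\label{prop:generic}
Let $J\subseteq R^+$ be a finitely generated ideal containing a power of $\p$, and let $\varepsilon>0$. For all $\q$ in a nonempty open subset of $\Spec R/\p$,
\[
\bigl|\Lambda_{R_\q}(J+(\ul f_\q))-\Lambda_{R_\p}(J)\bigr|<\varepsilon.
\]
\end{proposition}
\begin{proof}
Otherwise, the set of $\q$ where this fails meets every nonempty open set. Choose an ultrafilter on $\Spec R/\p$ containing that set and all nonempty open sets. For each finitely generated $I\subseteq R^+$ containing a power of $\p$, let $\Lambda'(I)\in[0,\infty]$ be the limit of $\Lambda_{R_\q}(I+(\ul f_\q))$ along the ultrafilter. An element of $R\setminus\p$ is a unit at almost every $\q$, so $\Lambda'(I)$ depends only on $IR^+_\p$.

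Suppose $IR_\p^+$ is generated by $\dim R_\p$ elements $\ul y$ of a normal finite extension $S$. Then they generate $IR^+_\q$ for almost all $\q$. For such $\q$, the associativity formula gives
\[
e_{R_\q}(\ul y,\ul f_\q;S_\q)=e(\ul f_\q;(R/\p)_\q)\,e_{R_\p}(\ul y;S_\p)=e_{R_\p}(\ul y;S_\p).
\]
So $\Lambda'$ satisfies \eqref{eq:norm}. It is therefore finite on all open ideals, and is a colength function on $R_\p^+$. Theorem \ref{thm:char} gives $\Lambda'(J)=\Lambda_{R_\p}(J)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:semi}]
For (1), we may assume that $R$ is local, $\q=\m$, and $\dim R/\p=1$. By Theorem \ref{thm:slope} and Lemma \ref{lem:basic}(1),
\[
\kappa\,\ep(R_\p)\le\ep(\p+(f))\le\kappa\,\ep(R).
\]
Let $J\subsetneq J'$ be contractions to $R$ of open ideals of $R_\p$. Then $f$ is a nonzerodivisor modulo both, so $\ell((J'+(f^n))/(J+(f^n)))=n\kappa\,\ell(J'_\p/J_\p)$. Hence
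\[
\ep(J+(f^n))-\ep(J'+(f^n))\ge n\kappa\,\ell(J'_\p/J_\p)\,\sg(R).
\]
Dividing by $n\kappa$ and using Theorem \ref{thm:slope} gives $\sg(R_\p)\ge\sg(R)$.

For (2) and (3) we use Nagata's criterion. A subset of $\Spec R/p$ is open if it is stable under generization and, for each of its points $\p$, contains a nonempty open subset of $\Spec R/\p$. For the set $\{\ep<a\}$, the first condition is (1). The second is Proposition \ref{prop:generic} with $J=\p R^+$. This proves (2).

For (3), Kawasaki's theorem \cite{Kaw} says that $R$ is a quotient of a Gorenstein ring $G$. We may assume that the kernel has height zero, so $\omega=\Hom_G(R,G)\subseteq G$ is a canonical module. The question is local, so we may assume $\omega\cong R(K_R)$ and $n(K_R+\Delta)=\dv(h)$. At every prime, the top local cohomology of $\omega$ injects into that of $G$, by local duality and the equality $\Hom_G(\omega,G)=R$.

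We first check stability under generization, assuming as before that $R$ is local and $\dim R/\p=1$. Apply Corollary \ref{cor:convex} to $M=\omega$ and a socle generator $\xi$. We have
\[
\ell(R\xi_n)=\ell(G/(\ul y,f^n))-\ell(G/(\ul y,u,f^n))\ge n\kappa+O(1),
\]
because $u\notin(\ul y)G_\p$. Lemma \ref{lem:socle} gives $\psi(n)\ge(n\kappa+O(1))\,\sg(R,\Delta)$. Hence $\sg(R_\p,\Delta)\ge\sg(R,\Delta)$.

Now let $\p\ni p$ be any prime. Choose a system of parameters $\ul y$ of $G_\p$ and $u\in\omega$ such that $[u/\ul y]$ generates the socle at $\p$. Shrink $\Spec G$ around $\p$ so that $R/\p$ is regular, $\sqrt{(\ul y)}=(\ul y):u=\p$, and $G/(\ul y,u)$ has a finite filtration by copies of $R/\p$. For $\q\supseteq\p$, the sequence
\[
0\longrightarrow R/\p\xrightarrow{\ u\ }G/(\ul y)\longrightarrow G/(\ul y,u)\longrightarrow0
\]
then stays exact after localizing at $\q$ and reducing modulo $\ul f_\q$. So $[u/(\ul y,\ul f_\q)]$ generates the socle at $\q$. By \eqref{eq:size},
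\[
\sg(R_\q,\Delta)=\Lambda_{R_\q}(\ul y,\ul f_\q)-\Lambda_{R_\q}(\ul y,\theta u,\ul f_\q).
\]
By Proposition \ref{prop:generic}, this is arbitrarily close to $\sg(R_\p,\Delta)$ on a nonempty open subset of $\Spec R/\p$. So each set $\{\sg>a\}$ is open. The case $a=0$ is the BCM-regular locus.
\end{proof}

\section{Complements}\label{sec:comp}

\subsection{Flat Extensions}
Theorem \ref{thm:char} also gives mixed characteristic forms of inequalities of Kunz \cite{Kun76} and Yao \cite{Yao}.

\begin{corollary}
Let $(R,\m)\to R'$ be a flat local map of rings satisfying $(*)$. Then $\ep(R)\le\ep(R')$ and $\sg(R)\ge\sg(R')$. If $R'/\m R'$ is regular, then $\ep(R)=\ep(R')$.
\end{corollary}
\begin{proof}
Let $\ul f$ lift a system of parameters of $R'/\m R'$, with multiplicity $\kappa$ on that ring. For an open ideal $J$ in a normal finite extension $S$ of $R$, average $\Lambda_{R'}(\iota(J)+(\ul f))/\kappa$ over the $R$-embeddings $\iota\colon S\to R'^+$. This is a colength function on $R^+$. If $J$ has $d$ generators, the average is $e_{R'}(J+(\ul f);S\otimes_RR')/(\kappa[S:R])$. By flatness and the Koszul description of multiplicity, this equals $e_R(J;S)/[S:R]$. Theorem \ref{thm:char} gives
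\[
\ep(JR'+(\ul f))=\kappa\,\ep(J)\qquad\text{for open }J\subseteq R.
\]
This proves the last statement. For the inequalities, replace the $f_i$ by their $N$th powers. Then $\ell(R'/(JR'+(\ul f)))/\kappa$ tends to $\ell(R/J)$ as $N\to\infty$. Now apply Lemma \ref{lem:basic}(1) and the definition of $\sg(R')$.
\end{proof}

\subsection{Remaining Questions}
For a log $\Q$-Gorenstein pair, the signature is a single difference of values of $\Lambda_R$. In general it is an infimum of such differences, and Proposition \ref{prop:generic} controls only finitely many of them at once.

\begin{question}
Is $\p\mapsto\sg(R_\p)$ lower semicontinuous when $K_R$ is not $\Q$-Cartier?
\end{question}

The limit in Theorem \ref{thm:slope} also exists when $p\notin\p$. It defines a colength function in equal characteristic zero, but Theorem \ref{thm:char} does not apply to it. Knowing which local cohomology classes have size zero for this function would decide the following, which \cite{BMP24} answers in the finite type case.

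\begin{question}
For $(R,\Delta)$ as in Theorem \ref{thm:tau}, is $\tau(R,\Delta)[1/p]$ the multiplier ideal of $(R[1/p],\Delta)$?
\end{question}

\end{document}
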